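# Irrational Degrees of Ideal Growth and Normal Subgroup Growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finitely generated group of polynomial normal subgroup growth. When $G$ is nilpotent, du Sautoy–Grunewald proved that the degree of growth is rational, and they proved the same for ideal growth in rings of finite additive rank. We show that both statements fail in Krull dimension two. We construct finitely presented, torsion-free metabelian groups whose degree of normal subgroup growth is irrational, and a subring of finite index in $\mathbf Z[x]$ whose degree of ideal growth is $2+2/\sqrt3$. The same count gives a complex surface whose Hilbert scheme of $n$ points has dimension $(2+2/\sqrt3)n+o(n)$. For virtually metabelian groups, we obtain algebraic numbers of arbitrarily large degree.

## 1. Introduction

**1.1.** Let $G$ be a finitely generated group, and let $M$ be a finitely generated module over a commutative Noetherian ring $R$. We write
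$$\zeta^\lhd_G(s)=\sum_{K\lhd G}[G:K]^{-s}\quad\text{and}\quad \zeta_M(s)=\sum_{N\subseteq M}[M:N]^{-s},$$
where the sums run over normal subgroups and submodules of finite index. Let $\alpha^\lhd(G)$ and $\alpha(M)$ be their abscissae of convergence. When $G$ has infinitely many normal subgroups of finite index,
$$\alpha^\lhd(G)=\limsup_{n\to\infty}\frac{\log\#\{K\lhd G : [G:K]\le n\}}{\log n},$$
and similarly for $M$. We call $\alpha^\lhd(G)$ the *degree of normal subgroup growth* and $\alpha(R)$ the *degree of ideal growth*. This paper is about the following question.

**Question 1.** Let $G$ be a finitely generated metabelian group and $R$ a finitely generated commutative ring. Are $\alpha^\lhd(G)$ and $\alpha(R)$ rational whenever they are finite?

We will show that the answer is no in both cases.

**1.2.** We begin with the background. Zeta functions of groups and rings were introduced by Grunewald–Segal–Smith [GSS]. Lubotzky raised the problem of whether degrees of polynomial subgroup growth are rational: see [dSG, §1]. In [dSG], du Sautoy–Grunewald proved rationality for subgroups and normal subgroups of nilpotent groups, and for ideals of rings additively isomorphic to $\mathbf Z^d$.

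Polynomial growth extends beyond finite rank. Segal proved that a finitely generated commutative ring has polynomial ideal growth exactly when its Krull dimension is at most $2$, and gave a parallel criterion for normal subgroups of metabelian groups [Se1], [LS, Ch. 9]. Question 1 is the rationality problem over this whole range.

The classical formulas in dimension $2$ concern regular rings, and they give rational degrees. Lustig computed $\zeta_R$ for regular local rings [Lu], and Lynch extended his formula to certain noncommutative rings [Ly]. Likewise $\zeta_{\mathbf Z[x]}(s)=\prod_{j\geq1}\zeta(js-j)$ by [Se2], so $\alpha(\mathbf Z[x])=2$.

For any integer $r\geq1$, set
$$\rho_r=\Big(1+\frac1{\sqrt3}\Big)r.$$

**Theorem 2.** *For all sufficiently large $r$, there is a finitely presented, torsion-free metabelian group $G$, linear over $\mathbf Q(x)$, such that $\alpha^\lhd(G)=\rho_r$.*

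**Theorem 3.** *Let $R\subseteq\mathbf Z[x]$ be the finite-index subring of polynomials $f$ such that*
$$f(i)\equiv f(0) \pmod{49}\quad\text{and}\quad f'(i)\equiv f'(0)\pmod 7\qquad\text{for } i=1,2,3,$$
*and $f(4)\equiv f(5)\equiv f(0)\pmod 7$. Then $\alpha(R)=2+2/\sqrt3$.*

**1.3.** Both theorems come from a single Euler factor. Let $(P,\mathfrak m)$ be a complete regular local ring of dimension $2$ with residue field $\mathbf F_q$. Let
$$R_r(P)=\{(f_1,\ldots,f_{3r})\in P^{3r} : f_1\equiv\cdots\equiv f_{3r} \bmod \mathfrak m,\ \ f_1\equiv\cdots\equiv f_{2r}\bmod \mathfrak m^2\}.$$
Thus $R_1(P)$ describes three planes through a point, two of which are tangent there. Repeating each coordinate $r$ times embeds $R_1(P)$ into $R_r(P)$. In particular, every ideal of $R_r(P)$ is an $R_1(P)$-submodule of $P^{3r}$. In Section 3, we prove:

**Theorem 4.** *The following hold for large $n$, with all constants depending only on $r$.*

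1. *There are at most $q^{\rho_rn+O(n^{3/4})}$ $R_1(P)$-submodules of $P^{3r}$ of colength at most $n$.*
2. *At least $q^{\rho_rn-O(\sqrt n)}$ of them are ideals of $R_r(P)$ that contain $\mathfrak m^{O(\sqrt n)}P^{3r}$.*

The irrationality arises as follows. The colength of a submodule and the number of parameters on which it depends are both governed by quadratic forms in two variables, one for the tangent planes and one for the third plane. The largest ratio of these forms is an eigenvalue.

Since the estimates are uniform in $q$, they have a geometric consequence.

**Corollary 5.** *There is an integral complex surface $X$, with normalization $\mathbf A^2$ and a single singular point, such that*
$$\dim\operatorname{Hilb}^n(X)=(2+2/\sqrt3)\,n+O(n^{3/4}).$$
*In particular, $\dim\operatorname{Hilb}^n(X)$ is not eventually a quasi-polynomial in $n$.*

For comparison, the dimension is $2n$ when $X$ is smooth [F] or has rational double points [Z]. The Hilbert scheme is known to be reducible for large $n$ when $X$ is a cone of degree at least $5$ [MP], or a hypersurface with a point of multiplicity at least $5$ [GL].

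**1.4.** If we allow finite extensions of metabelian groups, then many more eigenvalues occur. For a finite simple graph $\Gamma$, let $\kappa(\Gamma)$ be the largest eigenvalue of its signless Laplacian, the sum of its degree and adjacency matrices.

**Theorem 6.** *If $\kappa(\Gamma)>4$, then for all sufficiently large $r$, there is a finitely presented, virtually metabelian group $G$ such that $\alpha^\lhd(G)=r\kappa(\Gamma)/4$. These numbers have unbounded degree over $\mathbf Q$.*

**Remark 1.1.** Our groups have infinite rank, so they say nothing about the rationality problem for *all* subgroups in a group of polynomial subgroup growth. Our rings are not normal, and we leave open whether normal examples exist.

**1.5.** Several of our tools are borrowed.

- The lower bounds count modules lying between nearby powers of $\mathfrak m$, following Iarrobino [I1].
- The upper bounds sort a submodule by its projections to the components of the normalization. In Section 6 this amounts to sorting it by the module it generates over the normalization, as Kivinen–Trinh do for curves [KT, §2].
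- Proposition 2.2 is a counting version of dimension estimates for punctual Hilbert and Quot schemes [I2, EL]. Filtrations like the one in its proof appear in [Se2, Ly].
- We obtain finite presentations by Baumslag's device of inverting $t$ and $1+t$ together [B].

The main new step is the sharp upper bound in Theorem 4. It follows from a weighted geometric mean of two estimates for submodules of $P^r$, which we prove in Section 2. Section 4 contains the proofs of Theorem 3 and Corollary 5. Sections 5 and 6 contain those of Theorems 2 and 6.

## 2. Submodules of a Free Module

**2.1.** In this section, we give two upper bounds for the number of submodules of $F:=P^r$ with given invariants. We write $\mathfrak m=(x,y)$, and $\ell$ for length. Implied constants depend only on $r$.

We will use the following observation several times. Let $E$ be a module-finite $P$-algebra whose semisimple quotient has at most $d$ simple factors. Then the units form a proportion at least $4^{-d}$ of $E$, because $\prod_{i\geq1}(1-2^{-i})>\frac14$. When $E$ is an endomorphism ring, we can take $d$ to be the number of isomorphism classes of indecomposable summands.

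**2.2.** Let $N\subseteq F$ have finite colength $n$, and let $Q=F/N$. There is a minimal free resolution
$$0\to P^a\xrightarrow{\ \varphi\ }P^{a+r}\to N\to0,$$
where $a=a(N)=\dim\operatorname{Tor}_2(Q,\mathbf F_q)$ is the dimension of the socle of $Q$. Modulo $\mathfrak m^2$, we can write $\varphi=x\varphi_x+y\varphi_y$ for linear maps $\varphi_x,\varphi_y:\mathbf F_q^a\to\mathbf F_q^{a+r}$. This pair is a Kronecker module $\mathsf K(N)$ of dimension $(a,a+r)$, well-defined up to isomorphism. We set
$$c(N)=a-\operatorname{rank}_{\mathbf F_q(t)}(t\varphi_x+\varphi_y).$$

If $N'\subseteq F$ is another submodule of finite colength, with data $a',\varphi'$, then
$$\operatorname{Ext}^1_P(N',N)=\operatorname{Mat}_{(a+r)\times a'}(P)\big/\{\beta\varphi'-\varphi\gamma\},\tag{2.1}$$
where $\beta,\gamma$ run over all matrices of the appropriate sizes.

**Lemma 2.1.** *We have $\ell(\operatorname{Ext}^1(N,N))+\ell(\operatorname{End}F/\operatorname{End}N)=2rn$. In particular, $a(N)^2\le2rn$.*

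*Proof.* Since $P$ has depth $2$, we have $\operatorname{Hom}(N,F)=\operatorname{End}F$. So there is an exact sequence
$$0\to\operatorname{End}F/\operatorname{End}N\to\operatorname{Hom}(N,Q)\to\operatorname{Ext}^1(N,N)\to\operatorname{Ext}^1(N,F)\to\operatorname{Ext}^1(N,Q)\to0.$$
By local duality, $\operatorname{Ext}^1(N,F)=\operatorname{Ext}^2(Q,F)$ has length $rn$. The resolution of $N$ shows that $\ell(\operatorname{Hom}(N,Q))-\ell(\operatorname{Ext}^1(N,Q))=rn$. This gives the identity. By (2.1), $\operatorname{Ext}^1(N,N)$ needs $a(a+r)$ generators, which gives the inequality. ∎

**2.3. The First Bound.** For partitions $\lambda,\nu$ with transposes $\lambda^t,\nu^t$, let $\langle\lambda,\nu\rangle=\sum_i\lambda^t_i\nu^t_i$ and $\|\lambda\|^2=\langle\lambda,\lambda\rangle$. If $T,T'$ are finite modules of types $\lambda,\nu$ over a discrete valuation ring, then $\operatorname{Hom}(T,T')$ has length $\langle\lambda,\nu\rangle$.

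**Proposition 2.2.** *For any $a,c\geq0$, the number of $N\subseteq F$ of colength $n$ with $a(N)\geq a$ and $c(N)\geq c$ is at most*
$$e^{O(n^{3/4})}\,q^{rn-(a^2+c^2)/2}.$$

*Proof.* Let $N_j=\{v\in F : x^jv\in N\}$, so that $N_0=N$ and $N_n=F$. Then $T_j=N_{j+1}/N_j$ is a module over the discrete valuation ring $P/x$. Let $\lambda^j$ be its type. Multiplication by $x$ embeds $T_{j+1}$ into $T_j$, so $\lambda^0\supseteq\lambda^1\supseteq\cdots$ is a plane partition of $n$. There are $e^{O(n^{2/3})}$ plane partitions of $n$, so we may fix one.

The torsion submodule of $N_j/xN_j$ is $xN_{j+1}/xN_j$. Hence
$$N_j/xN_j\simeq(P/x)^r\oplus T_j.$$
For $j=0$, this module is the cokernel of $\varphi$ mod $x$. Therefore, the first column of $\lambda^0$ has length $a(N)$, and the second has length $a(N)-\operatorname{rank}\varphi_y\geq c(N)$. So $\|\lambda^0\|^2\geq a^2+c^2$.

We now choose the $N_j$ in descending order. Given $N_{j+1}$, the module $N_j/xN_{j+1}$ is the kernel of a surjection $N_{j+1}/xN_{j+1}\to T_j$. This surjection is injective on torsion, because $xv\in N_j$ implies $v\in N_{j+1}$. So the number of choices for $N_j$ is at most
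$$q^{r|\lambda^j|}\cdot\frac{\#\{\text{injections } T_{j+1}\to T_j\}}{|\operatorname{Aut}T_j|}.$$
If $\lambda^j=\lambda^{j+1}$, then the fraction equals $1$. Otherwise, since $\lambda^j$ has at most $\sqrt{2|\lambda^j|}$ distinct parts, the fraction is at most
$$4^{\sqrt{2|\lambda^j|}}\,q^{\langle\lambda^{j+1},\lambda^j\rangle-\|\lambda^j\|^2}\le4^{\sqrt{2|\lambda^j|}}\,q^{(\|\lambda^{j+1}\|^2-\|\lambda^j\|^2)/2}.$$
For the indices of this second kind, the sizes $|\lambda^j|$ are positive and distinct. So there are at most $\sqrt{2n}$ such indices, and by Cauchy–Schwarz, the sum of $\sqrt{2|\lambda^j|}$ over them is at most $(2n)^{3/4}$. The product over all $j$ is therefore at most $4^{(2n)^{3/4}}q^{rn-\|\lambda^0\|^2/2}$. ∎

**2.4. The Second Bound.** For Kronecker modules, we write $\hom$ and $\operatorname{ext}$ for the $\mathbf F_q$-dimensions of $\operatorname{Hom}$ and $\operatorname{Ext}^1$.

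**Proposition 2.3.** *Let $\mathsf K$ be a Kronecker module of dimension $(a,a+r)$. The number of $N\subseteq F$ of colength $n$ with $\mathsf K(N)\simeq\mathsf K$ is at most*
$$q^{2rn-a^2-\operatorname{ext}(\mathsf K,\mathsf K)+O(a+1)}.$$

*Proof.* Give $\operatorname{Mat}_{(a+r)\times a}(P)$ its Haar probability measure. For $N$ as in the statement, let $\Omega_N$ be the orbit of $\varphi$ under $\mathrm{GL}_{a+r}(P)\times\mathrm{GL}_a(P)$.

Modulo $\mathfrak m^k$, the stabilizer of $\varphi$ lies in the kernel of the linear map $(\beta,\gamma)\mapsto\beta\varphi-\varphi\gamma$. The invertible pairs form a proportion at least $\frac1{16}$ of the domain of this map, so the orbit is at least $\frac1{16}$ as large as its image. By (2.1), the cokernel is a quotient of $\operatorname{Ext}^1(N,N)$. Since $\Omega_N$ is compact, letting $k\to\infty$ gives
$$\operatorname{vol}(\Omega_N)\geq\tfrac1{16}\,|\operatorname{Ext}^1(N,N)|^{-1}.$$

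Any isomorphism between submodules of finite colength extends to an automorphism of $F$. So the number of such submodules isomorphic to $N$ is $[\operatorname{Aut}F:\operatorname{Aut}N]$. As $N$ has at most $r$ indecomposable summands, Lemma 2.1 gives
$$[\operatorname{Aut}F:\operatorname{Aut}N]\le4^r[\operatorname{End}F:\operatorname{End}N]\le4^{r+2}q^{2rn}\operatorname{vol}(\Omega_N).$$
Non-isomorphic modules have disjoint orbits $\Omega_N$. So the number we want is at most $4^{r+2}q^{2rn}$ times the volume of the set of matrices over $\mathfrak m$ whose linear part is isomorphic to $\mathsf K$. That volume is
$$q^{-3a(a+r)}\,\frac{|\mathrm{GL}_a(\mathbf F_q)|\,|\mathrm{GL}_{a+r}(\mathbf F_q)|}{|\operatorname{Aut}\mathsf K|}.$$
Finally, $|\operatorname{Aut}\mathsf K|\geq4^{-2a-r}q^{\hom(\mathsf K,\mathsf K)}$, and the Euler form gives
$$\hom(\mathsf K,\mathsf K)-\operatorname{ext}(\mathsf K,\mathsf K)=a^2+(a+r)^2-2a(a+r).$$
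So the volume is at most $4^{2a+r}q^{-a(a+r)-\operatorname{ext}(\mathsf K,\mathsf K)}$. ∎

**2.5.** We recall the classification of Kronecker modules [ARS, §VIII.7]. Every Kronecker module is a direct sum of:

- preprojective modules $\mathsf X_i$, of dimension $(i,i+1)$ with $i\geq0$;
- preinjective modules $\mathsf Y_j$, of dimension $(j+1,j)$ with $j\geq0$;
- a regular module $\mathsf Z$, of dimension $(g,g)$ with $g\geq0$.

Regular modules correspond to torsion sheaves on $\mathbf P^1_{\mathbf F_q}$, hence to finitely supported families of partitions $(\lambda_z)$ indexed by closed points. We have
$$\operatorname{ext}(\mathsf X_i,\mathsf X_{i'})=\max(i-i'-1,0),\qquad\operatorname{ext}(\mathsf Y_j,\mathsf Y_{j'})=\max(j'-j-1,0),$$
$$\operatorname{ext}(\mathsf Y_j,\mathsf X_i)=i+j+2,\qquad\operatorname{ext}(\mathsf Y_j,\mathsf Z)=\operatorname{ext}(\mathsf Z,\mathsf X_i)=g,$$
$$\operatorname{ext}(\mathsf Z,\mathsf Z')=\sum_z\deg(z)\langle\lambda_z,\lambda'_z\rangle,$$
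while $\operatorname{ext}(\mathsf X_i,\mathsf Z)$, $\operatorname{ext}(\mathsf X_i,\mathsf Y_j)$ and $\operatorname{ext}(\mathsf Z,\mathsf Y_j)$ vanish. The regular modules are enumerated by $\prod_{i\geq1}(1-t^i)^{-1}(1-qt^i)^{-1}$. It follows that there are $q^{O(a+1)}$ isomorphism classes of Kronecker modules of dimension $(a,a+r)$.

In these terms, $\mathsf K(N)$ has $c(N)$ preinjective summands and $c(N)+r$ preprojective summands. We set $\epsilon(N)=\operatorname{ext}(\mathsf Z,\mathsf Z)$, where $\mathsf Z$ is its regular part.

**Lemma 2.4.** *Let $N_1,N_2\subseteq F$ have finite colength, with invariants $\mathsf K_\nu,a_\nu,c_\nu,\epsilon_\nu$ for $\nu=1,2$. Then:*

1. $\operatorname{ext}(\mathsf K_1,\mathsf K_1)\geq c_1(a_1+c_1)+\epsilon_1$.
2. *The length of $\operatorname{Hom}_P(N_1/\mathfrak m^2N_1,F/N_2)$ is at most*
$$a_1a_2+a_1c_2+a_2c_1+\tfrac12(\epsilon_1+\epsilon_2)+O(a_1+a_2).$$

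*Proof.* For (1), let $b$ be the sum of the indices $i,j$ of all the summands $\mathsf X_i,\mathsf Y_j$ of $\mathsf K_1$. Then $a_1=b+c_1+g$. The pairs $(\mathsf Y_j,\mathsf X_i)$ contribute at least $c_1b+2c_1^2$. The pairs $(\mathsf Y_j,\mathsf Z)$ contribute $c_1g$, and $(\mathsf Z,\mathsf Z)$ contributes $\epsilon_1$. Adding these proves (1).

For (2), the Matlis dual of $F/N_2$ is $\operatorname{Ext}^2(F/N_2,P)=\operatorname{Ext}^1(N_2,P)$. So the Matlis dual of the module in question is
$$\operatorname{Ext}^1(N_2,P)\otimes N_1/\mathfrak m^2N_1=\operatorname{Ext}^1(N_2,N_1)\otimes P/\mathfrak m^2.$$
By (2.1), this has length $a_2(a_1+r)+\operatorname{ext}(\mathsf K_2,\mathsf K_1)$.

Let $\mathsf W,\mathsf W'$ be indecomposable, of dimensions $(w_0,w_1)$ and $(w_0',w_1')$, and not both regular. The formulas above show that
$$\operatorname{ext}(\mathsf W,\mathsf W')\le w_0\,[\mathsf W'\text{ is preprojective}]+w_1'\,[\mathsf W\text{ is preinjective}].$$
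Summing over summands, and applying Cauchy–Schwarz to the regular parts, we get
$$\operatorname{ext}(\mathsf K_2,\mathsf K_1)\le a_2(c_1+r)+(a_1+r)c_2+\tfrac12(\epsilon_1+\epsilon_2).$$
Since $c_2\le a_2$, this proves (2). ∎

**Example 2.5.** Neither of Propositions 2.2 and 2.3 implies the other. Take $r=1$. For $N=(x,y^n)$, we have $a=1$, and their exponents are about $n$ and $2n$. For $N=(x,y^2)^k$, we have $n=k(k+1)$ and $(a,c,\epsilon)=(k,0,k^2)$, and their exponents are about $k^2/2$ and $O(k)$.

## 3. Three Planes

**3.1.** In this section, we prove Theorem 4. Throughout, $\theta=1/\sqrt3$ and $\rho=\rho_r=(1+\theta)r$. Both parts rest on the identity
$$(1+\theta)\Big(\frac{h^2}4+\frac{u^2}2\Big)-\frac{h^2+hu+u^2}3=\frac{\sqrt3-1}{12}\big(h-(1+\sqrt3)u\big)^2.\tag{3.1}$$

**3.2.** Write $P^{3r}=F_1\oplus F_2\oplus F_3$, where each $F_\nu$ is a copy of $F$ on which $R_1(P)$ acts through its $\nu$th coordinate. To an $R_1(P)$-submodule $N$ of finite colength, we attach the $P$-modules
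$$N_1=\operatorname{pr}_1N,\qquad N_2=N\cap F_2,$$
$$N_3=\operatorname{pr}_3N,\qquad N_3'=\operatorname{pr}_3(N\cap(F_2\oplus F_3)),\qquad N_3''=N\cap F_3.$$
Since $(0,0,f)\in R_1(P)$ for all $f\in\mathfrak m$, we have a flag
$$\mathfrak mN_3\subseteq N_3''\subseteq N_3'\subseteq N_3.\tag{3.2}$$
Let $l,i,j$ be the dimensions of its successive quotients, from left to right. Let $n_\nu$ be the colength of $N_\nu$ in $F_\nu$, and let $\mathsf K_\nu,a_\nu,c_\nu,\epsilon_\nu$ be its other invariants. Then $l+i+j=a_3+r$, and the colength of $N$ is $n_1+n_2+n_3+j$.

**Lemma 3.1.** *The number of $N$ with given $N_1,N_2,N_3$ and $l,i,j$ is at most*
$$64\,q^{\,ij+(i+j)l+ia_2+j(a_1+r)}\,|\operatorname{Hom}_P(N_1/\mathfrak m^2N_1,F_2/N_2)|.$$

*Proof.* There are at most $64q^{ij+(i+j)l}$ flags (3.2). Fix one.

Let $\bar N$ be the projection of $N$ to $F_1\oplus F_3$. It surjects onto $N_1$ with kernel $N_3'$. So it is determined by a $P$-linear map $N_1\to N_3/N_3'$, and there are $q^{j(a_1+r)}$ such maps.

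Given $\bar N$, the module $N$ is determined by an $R_1(P)$-linear map $\psi:\bar N\to F_2/N_2$. The restriction of $\psi$ to $N_3'$ kills $N_3''$, so it amounts to a linear map from $N_3'/N_3''$ to the socle of $F_2/N_2$. There are $q^{ia_2}$ such maps.

Two maps $\psi$ with the same restriction differ by an $R_1(P)$-linear map $N_1\to F_2/N_2$. For $f\in\mathfrak m^2$, the element $(f,0,0)\in R_1(P)$ acts by $f$ on the source and by $0$ on the target. So this difference factors through $N_1/\mathfrak m^2N_1$. ∎

**3.3. Proof of Theorem 4(1).** Suppose that $N$ has colength at most $n$. By Lemma 2.1, $a_\nu=O(\sqrt n)$ for each $\nu$. So there are $q^{O(\sqrt n)}$ possibilities for the tuple $(n_1,n_2,n_3,\mathsf K_1,\mathsf K_2,l,i,j)$, and we may fix it. Below, we take logarithms to base $q$ and omit errors of size $O(n^{3/4})$.

For $\nu=1,2$, we bound the number of choices of $N_\nu$ by the geometric mean of Propositions 2.3 and 2.2, with weights $\theta$ and $1-\theta$. By Lemma 2.4(1), its logarithm is at most
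$$\begin{aligned}&\theta\big(2rn_\nu-a_\nu^2-a_\nu c_\nu-c_\nu^2-\epsilon_\nu\big)+(1-\theta)\big(rn_\nu-\tfrac12a_\nu^2-\tfrac12c_\nu^2\big)\\&\qquad=\rho n_\nu+a_\nu c_\nu-\tfrac{1+\theta}2(a_\nu+c_\nu)^2-\theta\epsilon_\nu.\end{aligned}$$
For $N_3$, Proposition 2.2 and Lemma 2.1 give the bound
$$rn_3-\tfrac12a_3^2\le\rho n_3-\tfrac{1+\theta}2a_3^2.$$
For the remaining choices, Lemmas 3.1 and 2.4(2) give the bound
$$(a_1+i)(a_2+j)+(i+j)l+a_1c_2+a_2c_1+\tfrac12(\epsilon_1+\epsilon_2).$$

We add these four expressions. Since $\theta>\frac12$, the terms in $\epsilon_1,\epsilon_2$ have a nonpositive sum, and we discard them. Set
$$a=a_1+a_2,\qquad h=a_1+a_2+c_1+c_2,\qquad u=i+j.$$
Since $a_3=u+l-r$, the total is at most $\rho n+D$, where
$$D=a(h-a)+(a_1+i)(a_2+j)+ul-\tfrac{1+\theta}2\big((a_1+c_1)^2+(a_2+c_2)^2+(u+l)^2\big).$$

It remains to show that $D\le0$. We have
$$(a_1+i)(a_2+j)\le\tfrac14(a+u)^2,\qquad(a_1+c_1)^2+(a_2+c_2)^2\geq\tfrac12h^2,$$
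and also $ul-\frac{1+\theta}2(u+l)^2\le-\frac{1+\theta}2u^2$, as $u,l\geq0$. Moreover,
$$a(h-a)+\frac{(a+u)^2}4=\frac{h^2+hu+u^2}3-\frac{(3a-2h-u)^2}{12}.$$
Therefore
$$D\le\frac{h^2+hu+u^2}3-(1+\theta)\Big(\frac{h^2}4+\frac{u^2}2\Big),$$
which is nonpositive by (3.1). ∎

**3.4. Proof of Theorem 4(2).** Write $F_{12}=F_1\oplus F_2$. Then $R_r(P)=P+\mathfrak c$, where $\mathfrak c=\mathfrak m^2F_{12}\oplus\mathfrak mF_3$. For an integer $\tau\geq2$, let $k=\lfloor\frac12(1+\sqrt3)\tau\rfloor$, and set
$$U=\mathfrak m^kF_{12}\oplus\mathfrak m^\tau F_3,\qquad U'=\mathfrak m^{k+2}F_{12}\oplus\mathfrak m^{\tau+1}F_3.$$
We have $U\subseteq\mathfrak c$ and $\mathfrak cU=U'$. So every $P$-module between $U'$ and $U$ is an ideal of $R_r(P)$.

Let $h=2r(k+1)$ and $u=r(\tau+1)$ be the numbers of generators of the two summands of $U$. Let $d=\lfloor(h-u)/3\rfloor$. There are at least $q^{d(h-d)}$ modules $V$ such that
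$$\mathfrak m^{k+1}F_{12}\subseteq V\subseteq\mathfrak m^kF_{12}\quad\text{and}\quad\ell(V/\mathfrak m^{k+1}F_{12})=d.$$
For each of them, $\mathfrak mV/\mathfrak m^{k+2}F_{12}$ has dimension at most $2d\le h$. So we can fix a module $V'$ between $\mathfrak mV$ and $\mathfrak m^{k+1}F_{12}$ with $\ell(V'/\mathfrak m^{k+2}F_{12})=2d$.

The quotient $(V\oplus\mathfrak m^\tau F_3)/(V'\oplus\mathfrak m^{\tau+1}F_3)$ is an $\mathbf F_q$-vector space. Its subspace $\mathfrak m^{k+1}F_{12}/V'$ has codimension $d+u$ and dimension at least $h-2d$. Every complement to this subspace gives a $P$-module $N$ between $U'$ and $U$. We recover $V$ from $N+\mathfrak mU=V\oplus\mathfrak m^\tau F_3$, so these modules are all distinct. The logarithm to base $q$ of their number is at least
$$d(h-d)+(d+u)(h-2d)=\frac{h^2+hu+u^2}3-O(1).$$

By our choice of $k$, we have $h-(1+\sqrt3)u=O(1)$. So by (3.1), the last expression equals
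$$\rho\Big(\frac{h^2}{4r}+\frac{u^2}{2r}\Big)-O(1).$$
The colength of $U'$ in $P^{3r}$ is $\frac{h^2}{4r}+\frac{u^2}{2r}+O(\tau)$. Take $\tau$ maximal such that this colength is at most $n$. Then $\tau=O(\sqrt n)$ and the colength is $n-O(\sqrt n)$, which gives the result. ∎

## 4. Rings and Hilbert Schemes

**4.1.** In this section, we deduce Theorem 3 and Corollary 5. If $M$ is a finitely generated module over a finitely generated commutative ring, then
$$\zeta_M(s)=\prod_{\mathfrak n}\zeta_{\hat M_{\mathfrak n}}(s),$$
where $\mathfrak n$ runs over maximal ideals and $\hat M_{\mathfrak n}$ is the completion. A crude bound suffices for the regular points.

**Lemma 4.1.** *For the $\mathbf Z[x]$-module $\mathbf Z[x]^r$, the Euler product converges when $s>r+2$.*

*Proof.* By Proposition 2.2, the factor at a maximal ideal with residue field $\mathbf F_q$ is at most
$$1+q^{r-s}\sum_{n\geq1}e^{O(n^{3/4})}2^{(r-s)(n-1)}=1+O(q^{r-s}).$$
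There are at most $q$ such maximal ideals, and $\sum_qq^{1+r-s}$ converges. ∎

**4.2.** Let $p\geq3r$ be prime, and take $P=\mathbf Z_p[\![x]\!]$. We define
$$R_{r,p}=\{f\in\mathbf Z[x] : (f(x),f(x+1),\ldots,f(x+3r-1))\in R_r(P)\}.$$
By the Chinese remainder theorem, the map $\mathbf Z[x]\to(P/\mathfrak m^2)^{3r}$ used here is surjective. Let $J$ be its kernel. Then $R_{r,p}$ contains $J$, so it has finite index in $\mathbf Z[x]$, and it is a finitely generated ring by the Artin–Tate lemma.

The ring $R_{r,p}/J$ is local. Let $\mathfrak n$ be the corresponding maximal ideal of $R_{r,p}$. Completing at $\mathfrak n$ turns the inclusion $R_{r,p}\subseteq\mathbf Z[x]$ into $R_r(P)\subseteq P^{3r}$. At every other maximal ideal of $R_{r,p}$, the inclusion becomes an isomorphism.

**4.3. Proof of Theorem 3.** The ring in the theorem is $R_{2,7}$. By Theorem 4, its Euler factor at $\mathfrak n$ has abscissa $\rho_2=2+2/\sqrt3$. By Lemma 4.1 in rank $1$, the product of the other factors converges for $s>3$. Since $\rho_2>3$, we are done. ∎

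**4.4. Proof of Corollary 5.** Consider the polynomials in $\mathbf C[x,y]$ that have equal values at the points $(i,0)$ for $0\le i\le5$, and equal gradients at those with $0\le i\le3$. They form a subalgebra of finite codimension. Let $X$ be its spectrum. Then $X$ has one singular point, with complete local ring $R_2(\mathbf C[\![x,y]\!])$.

Define a graded ring $\mathcal R\subseteq\mathbf Z[x,y]^6$ by the same congruences as $R_2$, using the ideal $(x,y)$. It is a direct summand as a $\mathbf Z$-module, so its formation commutes with base change. Let $\mathcal H^m$ be the projective $\mathbf Z$-scheme of ideals of colength $m$ in $\mathcal R/\mathcal R_{>0}^m$, and let $d_m=\dim\mathcal H^m_{\mathbf C}$.

Given $n$, choose a prime $p$ such that $\dim\mathcal H^m_{\mathbf F_p}=d_m$ for all $m\le n$. By the Lang–Weil estimates, $d_m$ is then the limit superior of $\log_q|\mathcal H^m(\mathbf F_q)|$ as $q$ runs over the powers of $p$. Since the constants in Theorem 4 do not depend on $q$, we get
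$$d_n\le\rho_2n+O(n^{3/4})\quad\text{and}\quad\max_{m\le n}d_m\geq\rho_2n-O(\sqrt n).$$
Now stratify $\operatorname{Hilb}^n(X)$ by the length supported at the singular point. By [F],
$$\dim\operatorname{Hilb}^n(X)=\max_{m\le n}\big(d_m+2(n-m)\big).$$
As $\rho_2>2$, the asymptotic formula follows. An integer-valued quasi-polynomial of linear growth has rational slopes, which gives the last claim. ∎

## 5. Metabelian Groups

**5.1.** In this section, we pass from submodules to normal subgroups and prove Theorem 2. We allow a finite group of symmetries, which we will need in Section 6.

Let $R$ be a finitely generated commutative ring with an action of a finite group $\Phi$. Let $\mathfrak n$ be a $\Phi$-stable maximal ideal with residue field $\mathbf F_3$. After adding integers to a set of generators, we obtain a nonempty, finite, $\Phi$-stable set $T\subseteq1+\mathfrak n$ that generates $R$. Let
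$$R'=R[t^{-1},(1+t)^{-1} : t\in T].$$
Let $A$ be the free abelian group on symbols $g_t,g_t'$ for $t\in T$. Sending $g_t\mapsto t$ and $g_t'\mapsto1+t$ defines a $\Phi$-equivariant surjection $\mathbf ZA\to R'$. The group $H=A\rtimes\Phi$ is finitely generated and virtually abelian, so $\alpha^\lhd(H)<\infty$.

For any finitely generated $R$-module $M$ with a compatible $\Phi$-action, we set
$$M'=R'\otimes_RM\quad\text{and}\quad G(M)=M'\rtimes H.$$
We stress that $H$ does not depend on $M$.

**5.2.** We use two results of Bieri–Strebel [BS, Thm. A and Prop. 2.1] about a finitely generated $\mathbf ZA$-module $M'$. For a homomorphism $\chi:A\to\mathbf R$, let $A_\chi$ be the monoid where $\chi\geq0$.

- The group $M'\rtimes A$ is finitely presented if and only if, for every $\chi\neq0$, the module $M'$ is finitely generated over $\mathbf ZA_\chi$ or over $\mathbf ZA_{-\chi}$.
- The module $M'$ is finitely generated over $\mathbf ZA_\chi$ if and only if some element of $\mathbf ZA$ supported where $\chi>0$ acts on it as the identity.

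**Lemma 5.1.** *The group $G(M)$ is finitely presented.*

*Proof.* It suffices to treat the finite-index subgroup $M'\rtimes A$. Given $\chi\neq0$, choose $t$ such that the numbers $0,\chi(g_t),\chi(g_t')$ are not all equal. Then their minimum or their maximum is attained only once. Replacing $\chi$ with $-\chi$ if necessary, we may assume the former. The element $1+g_t-g_t'$ kills $M'$. Dividing it by its term of minimal $\chi$-value, we obtain an element supported where $\chi>0$ that acts as the identity. ∎

**Proposition 5.2.** *Let $\rho>\alpha^\lhd(H)$. Suppose that:*

1. *The sum of $[M:L]^{-s}$ over the $\Phi$-stable submodules $L$ of finite index converges for $s>\rho$.*
2. *As $n\to\infty$, at least $3^{\rho n-O(\sqrt n)}$ of these submodules have index at most $3^n$ and contain $\mathfrak n^{O(\sqrt n)}M$.*

*Then $\alpha^\lhd(G(M))=\rho$.*

*Proof.* Let $K$ be a normal subgroup of finite index in $G(M)$. Let $L'=K\cap M'$, which is a $\Phi$-stable $R'$-submodule, and let $B$ be the image of $K$ in $H$. Since $[K,M']\subseteq L'$, the group $B$ acts trivially on $M'/L'$. So $K/L'$ is the graph of an $H$-equivariant homomorphism $f:B\to M'/L'$.

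We claim that $f=0$. If $v\in M'/L'$ is fixed by $g_t$ and $g_t'$, then $v=(1+t)v=2v$. Hence $A$ fixes no nonzero element of $M'/L'$. As $A$ is abelian, it follows that $f$ vanishes on $B\cap A$. For $g\in A$ and $b\in B$, we have $gbg^{-1}b^{-1}\in B\cap A$, so $gf(b)=f(b)$. Thus $f(b)=0$, as claimed.

So $K=L'\rtimes B$. The elements $t$ and $1+t$ act on the finite module $M'/L'$ with finite order, so $M\to M'/L'$ is surjective. Its kernel is a $\Phi$-stable submodule of index $[M':L']$, which generates $L'$ over $R'$. Therefore $\zeta^\lhd_{G(M)}(s)$ is at most $\zeta_H^\lhd(s)$ times the sum in (1). This shows that $\alpha^\lhd(G(M))\le\rho$.

Conversely, let $L\supseteq\mathfrak n^kM$ be a $\Phi$-stable submodule. The elements $t$ and $1+t$ are units in $R/\mathfrak n^k$, of order dividing $e=2\cdot3^k$. So $M/L=M'/R'L$, and the subgroup $A^e$ of $e$th powers acts trivially on this quotient. Hence $R'L\rtimes A^e$ is a normal subgroup of $G(M)$, which determines $L$, and its index is
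$$[M:L]\cdot|\Phi|\cdot e^{2|T|}.$$
By (2), we obtain at least $3^{\rho n-O(\sqrt n)}$ normal subgroups of index at most $3^{n+O(\sqrt n)}$. So $\alpha^\lhd(G(M))\geq\rho$. ∎

**5.3. Proof of Theorem 2.** Take $\Phi$ trivial, take $R=R_{1,3}$ and $\mathfrak n$ as in §4.2, and take $M=\mathbf Z[x]^r$. Then $\hat M_{\mathfrak n}$ is the $R_1(P)$-module $P^{3r}$ for $P=\mathbf Z_3[\![x]\!]$, and $\mathfrak n^k\hat M_{\mathfrak n}=\mathfrak m^kP^{3r}$.

For large $r$, we have $\rho_r>\max(r+2,\alpha^\lhd(H))$. With $\rho=\rho_r$, hypothesis (1) of Proposition 5.2 then follows from Theorem 4(1) and Lemma 4.1. Hypothesis (2) follows from Theorem 4(2). So $G=M'\rtimes A$ satisfies $\alpha^\lhd(G)=\rho_r$, and it is finitely presented by Lemma 5.1.

Since $M'\subseteq\mathbf Q(x)^r$, the metabelian group $G$ is torsion-free. It embeds into the product of $A$ with the affine group of $\mathbf Q(x)^r$, so it is linear over $\mathbf Q(x)$. ∎

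## 6. Graphs

**6.1.** In this section, we prove Theorem 6. Let $V$ and $E$ be the vertex and edge sets of $\Gamma$, and let $\kappa=\kappa(\Gamma)>4$. Implied constants may now depend on $\Gamma$ as well as $r$.

The signless Laplacian is the product of the unsigned incidence matrix with its transpose. Therefore
$$\sum_{v\in V}\Big(\sum_{e\ni v}\mu_e\Big)^2\le\kappa\sum_{e\in E}\mu_e^2\qquad\text{for all }\mu\in\mathbf R^E.\tag{6.1}$$
By Perron–Frobenius, equality holds for some unit vector $\xi$ with nonnegative entries.

**6.2.** Let $\mathcal O=\mathbf Z[\frac12][x]$, and let $P=\mathbf Z_3[\![x]\!]$ be its completion at $(3,x)$. We set
$$S=\prod_{e\in E}\mathcal O[\sigma_e]/(\sigma_e^2-1)\simeq\mathcal O^{2|E|},\qquad\mathfrak n=(3,x)S,\qquad R=\mathcal O+\mathfrak n.$$
Then $R$ is a finitely generated ring with $R/\mathfrak n=\mathbf F_3$, and it agrees with $S$ away from $\mathfrak n$.

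Let $\Phi=\{\pm1\}^V$, with coordinate characters $\chi_v$. For $e=\{v,w\}$, we let $\Phi$ act on $\sigma_e$ through $\chi_v\chi_w$. Finally, let
$$M=\bigoplus_{e=\{v,w\}}\big(\mathcal O^rb_{e,v}\oplus\mathcal O^rb_{e,w}\big),$$
where $S$ acts on the summand indexed by $e$ through the factor indexed by $e$, the element $\sigma_e$ swaps the symbols $b_{e,v}$ and $b_{e,w}$, and $\Phi$ acts on $b_{e,v}$ through $\chi_v$. These actions are compatible, and $M$ is free of rank $r$ over $S$.

**Proposition 6.1.** *The number of $\Phi$-stable $R$-submodules of $\hat M_{\mathfrak n}$ of colength at most $n$ is at most $3^{r\kappa n/4+O(n^{3/4})}$. For large $n$, at least $3^{r\kappa n/4-O(\sqrt n)}$ of them contain $\mathfrak n^{O(\sqrt n)}\hat M_{\mathfrak n}$.*

*Proof.* Let $N$ be such a submodule. Then $SN$ is stable under both $S$ and $\Phi$, so
$$SN=\bigoplus_{e=\{v,w\}}\big(N_eb_{e,v}\oplus N_eb_{e,w}\big)\tag{6.2}$$
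for some $P$-submodules $N_e\subseteq P^r$. Their colengths $n_e$ satisfy $2\sum_en_e\le n$. Write $a_e=a(N_e)$. There are only polynomially many possibilities for the integers $n_e,a_e$, so we may fix them.

We have $\mathfrak mSN=\mathfrak nN\subseteq N$. Hence, given $SN$, the module $N$ is determined by one subspace in each isotypic component of $SN/\mathfrak mSN$. The $\chi_v$-component has dimension $w_v=\sum_{e\ni v}(a_e+r)$, so it has at most $3^{w_v^2/4+O(w_v)}$ subspaces.

We count the $N_e$ by Proposition 2.2, then apply (6.1) and the inequality $a_e^2\le2rn_e$. Up to $O(n^{3/4})$, the logarithm to base $3$ of the number of $N$ is at most
$$\sum_e\Big(rn_e+\Big(\frac\kappa4-\frac12\Big)a_e^2\Big)\le\frac{r\kappa}2\sum_en_e\le\frac{r\kappa}4\,n.$$

For the lower bound, let $\tau$ be a large integer, and let $U$ be the right-hand side of (6.2) with $N_e=\mathfrak m^{\lfloor\tau\xi_e\rfloor}P^r$. Every $\Phi$-stable subgroup between $\mathfrak mU$ and $U$ is an $R$-submodule, of colength at most $r\tau^2+O(\tau)$. Each $N_e$ needs $r\tau\xi_e+O(1)$ generators. Choosing a subspace of middle dimension in each isotypic component of $U/\mathfrak mU$, we obtain at least $3^{\kappa r^2\tau^2/4-O(\tau)}$ such submodules. It remains to take $\tau=\sqrt{n/r}-O(1)$. ∎

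**6.3. Proof of Theorem 6.** Apply the construction of §5.1 to $R,\Phi,\mathfrak n$. These data do not depend on $r$. Since $\kappa>4$, we have $r\kappa/4>\max(r+2,\alpha^\lhd(H))$ for large $r$.

Away from $\mathfrak n$, the Euler product for $\zeta_M$ converges when $s>r+2$, by Lemma 4.1 applied to each of the $2|E|$ copies of $\mathcal O$ in $S$. Together with Proposition 6.1, this verifies the hypotheses of Proposition 5.2 for $\rho=r\kappa/4$. So $\alpha^\lhd(G(M))=r\kappa/4$. The group $G(M)$ is virtually metabelian, and it is finitely presented by Lemma 5.1.

Finally, let $\Gamma$ be the Cartesian product of a triangle with a path on $m\geq2$ vertices. The invariant $\kappa$ is additive under Cartesian products. It equals $4$ for the triangle and $2+2\cos(\pi/m)$ for the path. Hence $\kappa(\Gamma)=6+2\cos(\pi/m)$, whose degree over $\mathbf Q$ tends to infinity with $m$. ∎

## References

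[ARS] M. Auslander, I. Reiten, S. O. Smalø. *Representation Theory of Artin Algebras*. Cambridge University Press, 1995.

[B] G. Baumslag. Subgroups of finitely presented metabelian groups. *J. Austral. Math. Soc.* 16 (1973), 98–110.

[BS] R. Bieri, R. Strebel. Valuations and finitely presented metabelian groups. *Proc. London Math. Soc.* (3) 41 (1980), 439–464.

[dSG] M. du Sautoy, F. Grunewald. Analytic properties of zeta functions and subgroup growth. *Ann. of Math.* 152 (2000), 793–833.

[EL] G. Ellingsrud, M. Lehn. Irreducibility of the punctual quotient scheme of a surface. *Ark. Mat.* 37 (1999), 245–254.

[F] J. Fogarty. Algebraic families on an algebraic surface. *Amer. J. Math.* 90 (1968), 511–521.

[GL] M. Graffeo, P. Lella. Components of the nested Hilbert scheme of few points. arXiv:2601.16765.

[GSS] F. Grunewald, D. Segal, G. C. Smith. Subgroups of finite index in nilpotent groups. *Invent. Math.* 93 (1988), 185–223.

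[I1] A. Iarrobino. Reducibility of the families of 0-dimensional schemes on a variety. *Invent. Math.* 15 (1972), 72–77.

[I2] A. Iarrobino. Punctual Hilbert schemes. *Mem. Amer. Math. Soc.* 10 (1977), no. 188.

[KT] O. Kivinen, M.-T. Q. Trinh. The Hilb-vs-Quot conjecture. arXiv:2310.19633.

[LS] A. Lubotzky, D. Segal. *Subgroup Growth*. Progress in Mathematics 212, Birkhäuser, 2003.

[Lu] G. Lustig. Über die Zetafunktion einer arithmetischen Mannigfaltigkeit. *Math. Nachr.* 14 (1955), 309–330.

[Ly] S. B. Lynch. Bushnell–Reiner zeta functions over two-dimensional semilocal rings. arXiv:2310.15545.

[MP] R. M. Miró-Roig, J. Pons-Llopis. Reducibility of punctual Hilbert schemes of cone varieties. *Comm. Algebra* 41 (2013), 1776–1780.

[Se1] D. Segal. On the growth of ideals and submodules. *J. London Math. Soc.* (2) 56 (1997), 245–263.

[Se2] D. Segal. Ideals of finite index in a polynomial ring. *Quart. J. Math. Oxford* (2) 48 (1997), 83–92.

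[Z] X. Zheng. The Hilbert schemes of points on surfaces with rational double point singularities. arXiv:1701.02435.
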